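# Entanglement entropy in interacting quantum spin chains with random couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the spin-1/2 antiferromagnetic Heisenberg chain with independent random couplings. For sufficiently strong disorder we prove that the entropy of a block of $L$ spins is asymptotic to $\frac{\log 2}{3}\log L$, as predicted by Refael and Moore. For the critical random $q$-state Potts chain the coefficient is $\frac{\log q}{6}$. We also show that the entanglement between macroscopic intervals is quantized and counts the singlets of a Brownian landscape. The proof is based on a multiscale analysis of crossing probabilities in the random-cluster representation.

## 1. Introduction

Vidal *et al.* [1] observed that the entropy of a block in a critical spin chain grows logarithmically with its length. Conformal field theory identifies the coefficient as a third of the central charge [2]. Jin and Korepin [3] derived this law for the XX chain. Its, Mezzadri and Mo [4] computed the limiting entropy of gapped finite range chains of XY type, and its divergence at a phase transition. These computations reduce to Toeplitz determinants, so they need both translation invariance and free fermions.

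A different logarithmic law is expected when the couplings are random. Ma, Dasgupta and Hu [5] proposed to treat the random Heisenberg chain by repeatedly freezing its strongest bond into a singlet. Fisher [6] argued that this procedure becomes exact at large distances, and Senthil and Majumdar [7] extended the argument to Potts chains. By counting the singlets that leave a block, Refael and Moore [8] predicted the effective central charge $\log 2$. The analogous count for Potts chains appears in [9].

The combinatorics of the procedure is understood rigorously in terms of extrema of Brownian motion [10, 11]. The difficulty is to relate it to the quantum ground state. The closest published theorems that we know are the following:

- entropy bounds for the quantum Ising chain away from criticality [12];
- a logarithmic lower bound for free fermions in the random dimer model [13];
- the rounding of first order quantum transitions by disorder [14];
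- the justification of Fisher's method for a classical random field chain [15].

In this paper we prove the Refael–Moore law for the interacting chains at strong disorder. The use of the random-cluster model to study entanglement goes back to [12]. Our induction on scales is in the spirit of [16], and the mixed boundary conditions of section 6 resemble the flower domains of [17].

## 2. Statement of results

Let $\xi_x$, $x\in\mathbb Z$, be independent copies of a non-constant random variable with values in $[1,2]$, and put $J_x=e^{-\sigma\xi_x}$. Up to the unit of energy, this covers the powers of any non-constant coupling bounded away from $0$ and $\infty$. We consider
$$H=\sum_x J_x\,\mathbf S_x\cdot\mathbf S_{x+1},\qquad H_q=-\sum_xJ_x\Pi_x .$$
In the Potts Hamiltonian $H_q$, with integer $q\ge2$, each odd $x$ carries a spin $z_x\in\{1,\dots,q\}$. For odd $x$, $\Pi_x$ projects this spin on the uniform superposition. For even $x$, $\Pi_x=\delta_{z_{x-1},z_{x+1}}$.

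A *chain* is a finite open chain whose first and last bonds are odd. Its ground state is unique. We write $S(y,y')$ for the von Neumann entropy of the spins in $[y,y']$, and $S_L=S(0,L)$.

**Theorem 1.** *There is $\sigma_0$, depending on $q$ and the law of $\xi$, such that for $\sigma\ge\sigma_0$ the Potts chain satisfies*
$$\lim_{L\to\infty}\mathbb E\,\sup\Big|\frac{S_L}{\log L}-\frac{\log q}{6}\Big|=0 .$$
*The supremum is over all chains that have the couplings $J_x$ on $[-L^2,L^2]$ and arbitrary positive couplings elsewhere. For the Heisenberg chain the same holds with the limit $\frac13\log2$.*

In particular the law holds in every thermodynamic limit, both in the mean and in probability.

To state the second result, let $B$ be a two-sided Brownian motion. For $t>0$ the line splits into *$t$-slopes*, on which $B$ alternately rises and falls by at least $t$ without moving back by $t$. Their endpoints are the *$t$-extrema*. When $t$ passes the height of a slope, that slope merges with its two neighbours. We call its pair of endpoints a *singlet* of that height.

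**Theorem 2.** *Let $\sigma\ge\sigma_0$ and $y_1<y_2<y_3<y_4$. Let $A_i$ be the block $[y_iL,y_{i+1}L]$ in any of the chains of theorem 1. Then the conditional mutual information $I(A_1:A_3|A_2)$, divided by $\log q$, converges in distribution to the number of singlets joining $[y_1,y_2]$ to $[y_3,y_4]$. For the Heisenberg chain the divisor is $2\log2$.*

**Remark 1.** The same laws are expected for arbitrarily weak disorder [6]. We do not prove this. The size of $\sigma$ is used to start the induction of section 5.

**Remark 2.** The Heisenberg statements follow from the case $q=4$, as shown in appendix A. From now on we consider $H_q$.

## 3. The random-cluster representation

Expanding $e^{-TH_q}$ gives the continuous time random-cluster model [18]. Bond $x$ is drawn as the column $[x,x+1]\times\mathbb R$, black if $x$ is odd and white if $x$ is even. A *bar* cuts its own column and joins the two neighbouring ones. The bars are Poisson with intensity $J_x/\sqrt q$, reweighted by $\sqrt q$ for each loop separating black from white. We use five standard facts [12, 18, 19].

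- **(F1)** The FKG inequality and the domain Markov property hold. The free and wired boundary conditions are extremal. The density of a larger boundary condition with respect to a smaller one is increasing.
- **(F2)** The conditional intensity of bars in column $x$ lies in $[J_x/q,J_x]$. Hence $d$ columns can be crossed in unit time with probability at least $e^{-C\sigma d}$ (finite energy).
- **(F3)** A shift by one exchanges the colours.
- **(F4)** Giving the black clusters independent uniform labels produces a Markov field of Potts spins. The ground state is $\sqrt P$, where $P$ is the law of the spins at time zero.
- **(F5)** Suppose that two ways of fixing the spins on a set differ only on $F$. The resulting fields can be coupled to agree outside the black cluster of $F$ in the measure wired on the fixed set. Paths are not continued through fixed spins.

A *rung* of $I\times[0,T]$ is a horizontal crossing and a *spine* is a vertical crossing. They are black unless stated otherwise. There is no spine exactly when there is a white rung.

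Let $r(I,T)$ be the infimum, over boundary conditions, of the probability of a rung. For $I\subset I'$, let $v(I,T;I')$ be the supremum, over boundary conditions on $I'\times[0,T]$, of the probability that $I\times[0,T]$ has no spine. We put $v(I,T)=v(I,T;I)$.

## 4. The merging of crossing estimates

For a function $U$ on an interval $I$ define
$$\operatorname{rise}(I)=\max_{x\le y}\,(U(y)-U(x)),\qquad\operatorname{fall}(I)=\max_{x\le y}\,(U(x)-U(y)).$$
We call $I$ an *ascent* if $U$ is minimal at its left end and maximal at its right end. Its *height* $h$ is then its rise and its *lag* is its fall. *Descents* are defined symmetrically. The $t$-slopes of $U$ are the alternating ascents and descents of height at least $t$ and lag less than $t$, with ties broken to the left. The union of a slope $A$ with its two neighbours is denoted by $A^\sharp$.

We say that $U$ is a *black chart of level $t$ and slack $\kappa$* if, with $T_0=e^{t-\kappa}\ge1$, its ascending and descending $t$-slopes satisfy respectively
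$$r(A^\sharp,T_0)\ge\big(1+e^{h(A)}/T_0\big)^{-1},\tag{A}$$
$$v(D,T;D^\sharp)\le Te^{-h(D)}\quad\text{for all }T\ge T_0 .\tag{B}$$
A *white chart* is defined by exchanging the colours and replacing $U$ by $-U$.

Fix a black chart with $\kappa$ large, and call its $t$-slopes *cells*. Increase the increments of $U$ inside the ascending cells, by a total of at least $2\kappa$ in each. In the rest of this section heights refer to the new function. Put
$$\Lambda=e^{\kappa/100},\quad\delta=e^{-\kappa/10},\quad T_k=2^kT_0,\quad f_0=t,\quad f_k=\log T_k+\kappa'\quad(1\le k\le k_*),$$
where $\kappa\le\kappa'\le1.01\kappa$ and $f_{k_*}\le\Lambda$. We work in a region where
$$\text{every interval with rise less than }f_{k_*}+3\kappa\text{ has length and fall at most }\Lambda.\tag{4.1}$$

A *run* is a union of at least three consecutive cells that begins and ends with a descent. It is *$f$-simple* if it does not contain two rises of size at least $f$ separated by a drop of at least $f$. For a union of cells, $\sharp$ adds one cell on each side.

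**Lemma 1.** *Let $0\le k\le k_*$ and $\rho=1/r-1$.*

(a) *Every $f_k$-simple run satisfies*
$$\rho(I,T_k)\le R_k(I):=\max\Big\{\delta,\ T_k^{-1}\exp\big(\operatorname{rise}(I)-2\kappa+2k\delta^{0.4}|I|\big)\Big\}.$$

(b) *Every descent $D$ made of cells, with lag less than $f_k$, satisfies $v(D,T;D^\sharp)\le Te^{-h(D)}$ for $T\ge T_k$.*

*Proof.* For $k=0$ these are (A) and (B). Assume them for $k$.

Let $I$ be an $f_{k+1}$-simple run and put $R=R_k(I)$. It contains ascents $A_1,\dots,A_m$, joined by descents $D_i$, all of height at least $f_k$ and lag less than $f_k$, and no further rise of size $f_k$. If $m\le1$ then $I$ is $f_k$-simple and $\rho\le R$.

Otherwise let $I_i=D_{i-1}\cup A_i\cup D_i$, with $I_1$ and $I_m$ extended to the ends of $I$. These runs are $f_k$-simple and have rise $h(A_i)$. Their rungs, together with spines in the $D_i$, form a rung of $I$. By (b) and FKG,
$$1+\rho(I,T_k)\le(1+\delta)^m\prod_i\big(1+R_k(I_i)\big).$$

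Suppose that $m'\ge2$ of the numbers $R_k(I_i)$ exceed $\delta$. By (4.1) the corresponding heights are at least $f_{k+1}$, so the drops between these ascents are less than $f_{k+1}$. The heights therefore add up to at most $\operatorname{rise}(I)+(m'-1)f_{k+1}$. The product of these $m'$ factors is then at most
$$R\,(4/\delta)^{m'}e^{-0.9\kappa(m'-1)}\le R .$$
If at most one $R_k(I_i)$ exceeds $\delta$, it is bounded by $R$. So in every case
$$1+\rho(I,T_k)\le(1+\delta)^{|I|}(1+R).\tag{4.2}$$

Two stacked rectangles give $\rho(I,2T)\le\min\{\rho(I,T)/2,\ \rho(I,T)^2\}$. If $R\le\delta^{0.6}$, then $|I|\le\Lambda$ and (4.2) gives $\rho\le2\delta^{0.6}$, whose square is less than $\delta$. If $R>\delta^{0.6}$, then (4.2) gives $\rho\le R\exp(2\delta^{0.4}|I|)$. This proves (a) for $k+1$.

Now let $D$ be a descent with lag in $[f_k,f_{k+1})$. Removing its $m\ge1$ ascents $A_i$ leaves descents $D_0,\dots,D_m$ of lag less than $f_k$. Their heights add up to at least $h(D)+mf_k$. Since $D_i^\sharp$ does not overlap any other $D_l$, successive conditioning gives
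$$v(D,T;D^\sharp)\le\prod_iTe^{-h(D_i)}\le Te^{-h(D)}\,(Te^{-f_k})^m,\qquad T\ge T_k.\tag{4.3}$$
Moreover, (4.2) shows that $r(D,T_k)\ge1/2$.

Put $\lambda=\lceil2\Lambda\rceil+2$. The probability that a white path in $D\times[0,T]$ crosses $\lambda$ layers of height $T_k$ is at most $2^{-\lambda}T/T_k$. Any other white rung lies in one of at most $2T/T_k$ windows of height at most $(\lambda+2)T_k$. Applying (4.3) to each window, we obtain
$$v(D,T;D^\sharp)\le2(\lambda+2)^2e^{-\kappa}\,Te^{-h(D)}+2^{-\lambda}T\le Te^{-h(D)} .\qquad\square$$

We record two consequences.

First, (4.3) holds for a descent of any lag. Choosing $k$ with $T_k\le T\le T_{k+1}$, we see that (b) holds for every descent made of cells when $T_0\le T\le T_{k_*}$.

Second, if (4.1) holds on the whole line, we obtain a chart of level $f_{k_*}$ and slack $\kappa'$ by adding $1/\Lambda$ to each increment in the ascending $f_{k_*}$-slopes. This addition absorbs the length-dependent factor in (a).

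## 5. The renormalized potential

Fix $\varepsilon=10^{-5}$, $a=10^{-7}$ and $p=10/a$. We then choose an integer $M$, an even integer $\ell_1$, and $\sigma$, each large in terms of the previous ones. The constants $c,C$ do not depend on $\ell_1$ or $\sigma$. Put
$$\ell_j=\ell_1M^{j-1},\qquad\kappa_j=100\log(\sigma\ell_{j+1}^3),\qquad\bar\mu_n(d)=\sigma n^a(d+n^{0.1})^{0.4}.$$
Let $t_0=\sigma$. For $j\ge1$ choose $t_j\in\sigma\ell_j^{1/2-a}+[0,1]$ so that $t_j-\kappa_j\equiv t_0-\kappa_0$ modulo $\log2$.

We construct black charts $U_j^+$ and white charts $U_j^-$, of level $t_j$ and slack $\kappa_j$. We also construct a *potential* $W_j$ whose increments lie between theirs. The increments of $U_j^+-U_j^-$ define a positive measure $\mu_j$.

At level zero, $W_0$ has the increment $(-1)^x\sigma\xi_x$ on bond $x$. We obtain $U_0^+$ by adding $\log q$ on the even bonds, and $U_0^-$ by subtracting $\log q$ on the odd ones. These are charts by (F2).

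Step $j$ consists of two operations.

**Tilting.** In the ascending cells of $U^+$ we add $2\kappa_{j-1}$ on the first bond. We also add $\sigma\ell_j^2$ on each of their bonds that lies in an interval of length $\ell_j$ on which $W_{j-1}$ rises by less than $2t_j$. We call these *forced jumps*.

Every interval of length $\ell_j$ now has a rise of $2t_j$, because descending cells are shorter than $\ell_j$. So (4.1) holds, and the last addition in section 4 gives a chart of level $t_j$. We treat $U^-$ symmetrically. Let $\nu_j$ be the measure that these changes add to $\mu=U^+-U^-$.

**Recalibration.** Let $A^\pm$ be $t_j$-slopes of $U^\pm$ with the same direction, whose endpoints differ by at most $\ell_j^{1/4}$. Their *core* is $A^+\cap A^-$ with $\ell_j^{1/4}$ bonds removed at each end. Suppose that:

- $A^\pm$ and their neighbours have lengths in $[\ell_j^{1-3a},\ell_j]$;
- $\mu(I)\le\bar\mu_{\ell_j}(|I|)$ for every interval $I$ in the core.

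On the core we then replace the increments of $U^\pm$ by those of $U^-+\theta^\pm\mu$. We replace the increments of $W$ by those of $U^-+\frac12(\theta^++\theta^-)\mu$.

For an ascent, $\theta^+$ is the least number in $[0,1]$ for which (A) holds for $A^+$. Then $\theta^-$ is the greatest number in $[0,\theta^+]$ for which the white version of (B) holds for $A^-$. For a descent we use the mirror rule. The replacement is made only if $A^\pm$ remain $t_j$-slopes.

The resulting functions are again charts. Both operations are local, so the data of level $j$ have dependence range $C\ell_j$. By (F3) the increments of $W_j$ over intervals of even length have mean zero. For $k\ge i$, the increments of $U_k^\pm$ and $W_k$ lie between those of
$$U_i^--\sum_{i<l\le k}\nu_l\qquad\text{and}\qquad U_i^++\sum_{i<l\le k}\nu_l .\tag{5.1}$$

The central estimate is that the two charts differ by much less than the fluctuations of the potential.

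**Proposition 1.** *For all $j\ge1$, $\ \|\mu_j([0,\ell_j])\|_p\le\sigma\ell_j^{1/3}$.*

We prove this in section 6. From now on a *scale* is a number $n\ge\ell_1$ together with an index $j$ such that $n\le\ell_{j+1}$, and $\ell_j\le n$ if $j\ge1$. We write $W=W_j$ and call $[-10n,10n]$ the *window*. An event is *negligible* if its probability is $O(n^{-D})$ for every $D$, uniformly in $\sigma$. The symbol $\Delta$ denotes an increment.

**Lemma 2.** *There is a Brownian motion $B$, with variance between $c\sigma^2$ and $C\sigma^2$, such that outside a negligible event*
$$|\Delta W-\Delta B|\le\sigma n^{-50\varepsilon}\sqrt d$$
*on every interval of length $d\ge n^{0.1}$ in the window.*

*Proof.* Let $w_i=W_i-W_{i-1}$. The conditions imposed on the cores give, deterministically,
$$|\Delta w_i|\le C\ell_i^{3a}\,\bar\mu_{\ell_i}(d)\le\sigma\ell_i^{0.41},\qquad d\le\ell_i .$$
The first bound shows that the levels with $\ell_i>d$ contribute at most $\sigma n^{-0.005}\sqrt d$.

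For $d\ge\ell_i$ the increment is a sum of centred terms with finite dependence range. Its $L^2$ norm is at most $C\sigma\ell_i^{-0.09}\sqrt d$. By Hoeffding's inequality it obeys this bound with an extra factor $\log n$, outside a negligible event. Hence we may replace $W$ by $W_i$, where $i$ is the last level with $\ell_i\le n^{0.01}$, or $i=0$ if there is none.

Divide the line into blocks of even length about $n^{0.03}$, separated by gaps of even length about $Cn^{0.01}$. The gaps contribute at most $C\sigma n^{-0.005}\sqrt d\log n$. The block sums are independent, centred and bounded by $C\sigma n^{0.03}$. Their variance per bond is of order $\sigma^2$, because $\sum_i\ell_i^{-0.09}$ is small.

Sakhanenko's theorem [20] couples independent centred variables $X_i$ with Gaussians of the same variances. The $D$-th moment of the largest difference of partial sums is at most $C_D\sum\mathbb E|X_i|^D$. The error from this coupling is therefore less than $\sigma n^{0.04}$, outside a negligible event. $\square$

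Consequently, outside a negligible event, the following hold in the window:

- $|\Delta W|\le\sigma n^a\sqrt{d+n^{0.1}}$ on every interval of length $d$;
- every interval of length $n$ has rise and fall at least $3\sigma n^{1/2-a}$;
- no interval of length $n^{1-3a}$ has oscillation as large as $\sigma n^{1/2-a}$.

In particular forced jumps are negligible, and descents of $U_j^+$ have length at least $\ell_j^{1-3a}$.

## 6. The asymptotics of crossing probabilities

In this section rise and fall refer to $W$. Put $e(d)=\sigma n^{3a}(d^{0.45}+n^{0.1})$.

**Lemma 3.** *Assume proposition 1 up to level $j$. Outside an event of probability $n^{-2}$, every interval $I$ of length $d$ in the window satisfies $(\mu_j+\nu_{j+1})(I)\le\bar\mu_n(d)$ and, for all $T\ge1$,*
$$1-r(I,T)\le\exp\big(-\lfloor Te^{-\operatorname{rise}(I)-e(d)}\rfloor\big),\qquad v(I,T)\le Te^{-\operatorname{fall}(I)+e(d)} .\tag{6.1}$$
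*The same bounds hold for white crossings, with rise and fall exchanged.*

*Proof.* By Markov's inequality we may assume that $\mu_i\le\sigma\ell_i^{1/3}n^{a/2}$ on every block $[k\ell_i,(k+1)\ell_i]$ meeting the window, for all $1\le i\le j$.

Let $d\ge n^{0.1}$. Take the last level $i$ with $\ell_i\le d^{0.9}$, or $i=0$ if there is none. Then $\mu_i(I)\le C\sigma n^{a/2}d^{0.4}$. For $i=0$ this holds because $\sigma$ is large. The bound on the number of cells gives the same estimate for $\sum_{l>i}\nu_l(I)$. By (5.1) this proves the first assertion. It also shows that $\Delta U_i^+$ differs from $\Delta W$ by at most $\bar\mu_n(d)$.

The cells of level $i$ have length at most $d^{0.9}$. So $I$ contains a run that misses at most $Cd^{0.9}$ bonds at each end. We apply lemma 1 to $U_i^+$ on this run.

Part (b), applied to the largest fall, gives the spine estimate. The errors come from $t_i$, from the tilts, and from the variation of $W$ on the end pieces. Each is at most $C\sigma n^ad^{0.45}$.

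Part (a), at the first stage where $f_k$ exceeds the rise, gives a rung of the run with probability at least $1/2$. The time needed exceeds $e^{\operatorname{rise}(I)}$ only by errors of the same size.

We extend this rung to $I$ by induction on $d$. For $d\le n^{0.1}$ we use (F2), and the spine estimate is trivial. An end piece of length $d'\le Cd^{0.9}$ has a rung with probability $1/2$ in a time $T'=\exp(C\sigma n^a\sqrt{d'}+e')$, where $e'$ is the error at length $d'$.

By translation invariance in time and finite energy, a prescribed point on one side of the piece is joined to the other side, within time $2T'$, with probability at least $e^{-C\sigma}/T'$. Attach such paths to both ends of a rung of the run, and repeat the attempt in disjoint time windows. This gives the rung estimate. The induction has a bounded number of steps, so its constants are absorbed by the factor $n^{3a}$. $\square$

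Let $0<b\le a$, let $t/(\sigma n^{1/2-b})\in[1,2]$, and put $\gamma=\sigma n^{1/2-\varepsilon}$. We call $B$ *regular* if the following hold in the window.

- **(R1)** The $(t-\gamma)$-slopes are also $(t+\gamma)$-slopes, and the values at distinct $t$-extrema differ by at least $\gamma$.
- **(R2)** The $t$-slopes have lengths in $[2n^{1-3b},n^{1-b}]$.
- **(R3)** $|B(y)-B(x)|\ge\sigma n^{-\varepsilon}\sqrt{|y-x|}$ whenever $x$ is a $t$-extremum, $y$ lies in an adjacent slope, and $|y-x|\ge n^{0.2}$.

For large $n$ regularity fails with probability at most $n^{-\varepsilon/2}$; see appendix B.

In the next two lemmas we assume regularity and the conclusions of lemmas 2 and 3. A *slope* now means a $t$-slope of $B$ with its endpoints moved by at most $n^{0.21}$. We take minima at even integers and maxima at odd integers. Put
$$\tau=e^{t-\gamma/2},\qquad E=C\sigma n^{1/4}.$$

**Lemma 4.** *Let $D$ be a descending slope and $2\tau\le T\le2e^t$. Under any boundary condition, any two points on the vertical sides of $D\times[0,T]$ are joined by a black path with probability at least $e^{-E}$. The same holds for white paths in an ascending slope.*

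*Proof.* Let $x$ be the right end of $D$. Put $I_d=[x-d,x]$ and $G(u)=W(x-u)-W(x)$. For $n^{1/4}\le d\le|D|$ we claim that
$$\operatorname{fall}(I_d)-\operatorname{rise}(I_d)\ge\sigma n^{-3\varepsilon}\sqrt d.\tag{6.2}$$
By (R3) the fall is at least $\max_{u\le d}G(u)\ge\frac12\sigma n^{-\varepsilon}\sqrt d$. The rise equals $G(u_1)-G(u_2)$ for some $u_1\le u_2\le d$. If $u_2\ge dn^{-3\varepsilon}$, then (R3) gives $G(u_2)\ge\sigma n^{-3\varepsilon}\sqrt d$. Otherwise the modulus of continuity of $W$ shows that the rise is less than half the fall. This proves (6.2).

Let $\tau_d=\exp(\operatorname{rise}(I_d)+\sigma n^{-4\varepsilon}\sqrt d)$. By (R1), $\tau_d\le\tau$. By (6.1) and (6.2), with probability at least $1/2$ every $I_d$ has both a rung in time $\tau_d$ and a spine of height $\tau_{d+1}$. These crossings are all connected.

A direct path across the first $n^{1/4}$ columns, supplied by (F2), joins $(x,0)$ to them. So $(x,0)$ is connected to the opposite side within time $\tau$, with probability at least $e^{-C\sigma n^{1/4}}$. The same holds from the left end, and downwards in time. Two such paths are joined by a spine of $D\times[0,T]$, which exists with probability at least $1/2$. The lemma follows from FKG. $\square$

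**Lemma 5.** *Consider a rectangle over $k$ consecutive slopes. Changing the boundary condition on its top side changes the probability of any event supported at distance $2\tau$ from that side by a factor of at most $e^{CkE}$.*

*Proof.* An *arc* is a path in the top strip of height $2\tau$ that joins the two top corners of a slope. It is black for a descent and white for an ascent. Let $\phi^*$ be the measure that is wired on top of the descents and free on top of the ascents. Let $F$ be an increasing event below the strip.

Under the wired condition, given $F$, all the white arcs occur with probability at least $e^{-kE}$. Below the highest such arcs the measure is dominated by $\phi^*$. Hence $\phi^{\rm wired}(F)\le e^{CkE}\phi^*(F)$. The black arcs give in the same way $\phi^{\rm free}(F)\ge e^{-CkE}\phi^*(F)$.

Decreasing events are treated by exchanging the colours. General events follow because the densities are monotone, by (F1). $\square$

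We also need an elementary inequality. Let $X_1,\dots,X_M\ge0$ have bounded dependence range and satisfy $\|X_i\|_p\le x$. Then for any event $F$,
$$\Big\|\mathbf 1_F\sum_iX_i\Big\|_p\le\big(C_pM^{1/p}+M^2\,\mathbb P(F)^{1/p}\big)\,x.\tag{6.3}$$
To see this, split each $X_i$ at the value $Mx$ and apply Rosenthal's inequality to the large parts.

*Proof of proposition 1.* For $j=1$ the tilts other than forced jumps total at most $C\kappa_0\ell_1\le\sigma$, and forced jumps are negligible. So the bound holds.

Let $j\ge2$, $n=\ell_j$, $t=t_j$, $b=a$ and $W=W_{j-1}$. Assume regularity and the conclusions of lemmas 2 and 3. By (R1) and (R3), the $t$-extrema of the tilted charts lie within $n^{0.2}$ of those of $B$. Changes of size $\bar\mu_n$ inside the cores do not move them. So every slope meeting $[0,n]$ is recalibrated.

Consider an ascent, and put $T_0=e^{t-\kappa_j}$ and $r_*=r(A^{+\sharp},T_0)$. Choose three consecutive slopes $D,A,D'$ with $A\subset A^+\cap A^-$ and with union inside both $A^{\pm\sharp}$. Let $F$ be the event that $A\times[2\tau,T_0-2\tau]$ has a rung. We compare boundary conditions on $(D\cup A\cup D')\times[0,T_0]$ in three steps.

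1. By lemma 5, the top and bottom can be changed from wired to free at the cost $e^{CE}$.
2. The lateral sides can then be made free at the cost of a constant. Indeed, spines in $D$ and $D'$ exist with probability at least $1/2$ and act as wired boundaries.
3. Given a rung of $A$, lemma 4 extends it across $A^{+\sharp}$ with probability at least $e^{-2E}$.

Thus $\phi^{\rm wired}(F)\le e^{CE}r_*$.

Now let $T\ge T_0$, with any boundary condition on $A^{-\sharp}\times[0,T]$. A rung of $A^-$ contains a rung of $A$. White rungs of $A$ appear in time $\tau$, so a black rung has vertical extent greater than $\sigma n\tau$ with probability at most $CT2^{-\sigma n}$. Any other rung either realizes one of $4T/T_0$ translates of $F$, or lies within $2\sigma n\tau$ of the top or bottom.

By (6.1), this last case has probability at most $C\sigma n\tau e^{-\operatorname{rise}(A)+e(n)}$. That is less than $r_*$, because $r_*\ge\frac12T_0e^{-h(A^+)}$ and $\gamma\gg e(n)+\kappa_j$. Altogether, $A^-$ has a rung with probability at most $(T/T_0)e^{CE}r_*$.

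Put $\hat h=\log(T_0/r_*)$. We have shown that (A) holds for $A^+$ with any height at least $\hat h$. We have also shown that the white condition (B) holds for $A^-$ with any height at most $\hat h-CE$. For equal values of $\theta$ the two heights differ by at most $E$. Therefore $(\theta^+-\theta^-)\mu(\text{core})\le CE$.

The ends of the slope carry mass at most $CE$ as well, and descents are treated symmetrically. By (R2) we conclude that $\mu_j([0,n])\le\sigma n^{0.3}$.

On the exceptional event we use $\mu_j\le\mu_{j-1}+\nu_j$. The count of cells gives $\|\nu_j([0,n])\|_p\le\sigma n^{0.3}$. The measure $\mu_{j-1}([0,n])$ is a sum of $M$ terms with bounded dependence range. So (6.3) gives
$$\|\mu_j([0,n])\|_p\le2\sigma n^{0.3}+\big(C_pM^{1/p}+2M^2n^{-\varepsilon/2p}\big)\,\sigma\ell_{j-1}^{1/3}.$$
For $M$ large, and then $\ell_1$ large, this is at most $\sigma n^{1/3}$. $\square$

## 7. The von Neumann entropy and the Brownian singlets

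Fix $0<b\le a$ and put $t=\sigma n^{1/2-b}$ and $T=e^t$. An ascending slope is *tall* if its height is at least $15t$.

Let $\mathcal G_n$ be the event that $B$ is regular, lemmas 2 and 3 hold, and every interval of length $n^{1-b}$ in the window contains a tall ascent. Its complement has probability at most $n^{-c}$. We work on $\mathcal G_n$, in any chain containing the window. An error is *tiny* if it is at most $\exp(-n^{1/10})$.

A tall ascent contains six consecutive intervals of rise at least $2t$, which we call *insulators*. Under any boundary condition an insulator has a white spine of height $2T$, up to a tiny probability. Place a cut between the third and fourth insulators of each tall ascent in $[-9n,9n]$, and call these cuts $g_0<\dots<g_m$.

Let $I=[g_i,g_{i+1}]$. Let $I'$ and $I''$ be obtained by adding one and two insulators respectively on each side.

**Lemma 6.** *Up to a tiny error in total variation, the law of the bars in $I'\times[-T/4,T/4]$ does not depend on the boundary condition on $I''\times[-T/2,T/2]$.*

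*Proof.* By (F1) it suffices to compare the extremal conditions on increasing events. The white spines allow us to make the lateral sides free and to move them to the outer ends of the tall ascents. The rectangle then lies over $k\le Cn^{3b}$ complete slopes.

We first change the top from wired to free, keeping the bottom wired. Reveal the two configurations from the top, in layers of height $4\tau$. By lemma 5 the two conditional laws of the lower half of a layer have ratio at most $e^{CkE}$. By lemma 4 that half contains an arc for every slope with probability at least $e^{-kE}$.

So with probability at least $e^{-CkE}$ we can make the two half-layers equal and containing such a *string of arcs*. There are at least $ce^{\gamma/2}$ layers and $kE\ll\gamma$, so one attempt succeeds up to a tiny probability.

After a success, the boundary conditions seen from below differ only in how the black arcs are wired to each other. Their relative density is bounded by $q^k$. It depends only on which arcs are connected from below. Up to a tiny probability they all are, through the spines and the wired bottom. Hence the density is constant outside an event of tiny probability.

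We then change the bottom in the same way, with the top free. In this case, up to a tiny probability, no two arcs are connected, since that would require a rung of an ascent. $\square$

The same repeated attempts show that every band of height $T/8$ contains a string of arcs, up to a tiny probability. So a black path that crosses such a band belongs to the spine cluster of one of the descents.

We now introduce some notation for the spins at time zero.

- $\alpha_i$ is the family of labels of the spine clusters in $[g_i,g_{i+1}]$, and $\alpha=(\alpha_i)$.
- $\zeta_i$ denotes the spins on the two insulators adjacent to $g_i$.
- $x_i$ denotes the remaining spins in $[g_i,g_{i+1}]$.

**Lemma 7.** *Up to tiny errors in total variation:*

(i) *$\zeta_i$ is independent of $\alpha$ and of the spins outside its ascent.*

(ii) *Given $\alpha_i$ and the halves of $\zeta_i,\zeta_{i+1}$ that lie in $[g_i,g_{i+1}]$, the spins $x_i$ are independent of all other spins at time zero and all other labels.*

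(iii) *$\alpha_i$ is a function of the spins in $[g_i,g_{i+1}]$.*

*Proof.* The support of $\zeta_i$ is surrounded by white spines in the next two insulators and by white rungs of the ascent. So (i) follows from (F5).

For (ii), let $I=[g_i,g_{i+1}]$ and condition also on the rows of spins on $I\times\{\pm T\}$. The two insulators at the ends of $I$ contain white spines from time $0$ to times $\pm T$. By (F5), the conditional law of $(x_i,\alpha_i)$ given the other spins depends only on the rows and on the two halves.

It remains to remove the rows. By the strings of arcs and the insulators, the spins on $I\times\{0\}$ are determined by three things: the bars in $I'\times[-T/4,T/4]$, independent labels for the clusters inside that box, and $\alpha_i$.

The rows and $\alpha_i$ are determined by bars and labels outside $I''\times[-T/2,T/2]$. This is because, for the relevant clusters, that box only transmits the spines; the outermost insulators keep lateral clusters away from it. By lemma 6, given $\alpha_i$, the spins on $I\times\{0\}$ are independent of the rows. Their conditional law is moreover the same for all boundary conditions. This proves (ii).

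For (iii), we may therefore work in a slab of height $2T$ over the slopes meeting $I$, with free boundary conditions. There the labels $\alpha_i$ are independent and uniform. Given all the spins at time zero, the upper and lower halves are independent. Yet their spines carry the same labels. Hence $\alpha_i$ is determined by the spins at time zero, and by (F5) only those in $I$ matter. $\square$

Let $z$ consist of $\zeta_0$, $\zeta_m$ and the spins outside $[g_0,g_m]$. By (i) and (ii), the joint law of the spins and $\alpha$ factorizes, up to a tiny error, as
$$P(z,\alpha)\prod_{0<i<m}P(\zeta_i)\prod_iP(x_i\mid\alpha_i,\text{ the two halves}).$$

The ground state is $\sqrt P$, and closeness in total variation gives closeness of square roots in norm. By (iii), an isometry acting in $[g_i,g_{i+1}]$ copies $\alpha_i$ into a new register. A controlled unitary in the same interval then maps $\sqrt{P(x_i\mid\cdot)}$ to a fixed vector. What remains is
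$$\Phi\otimes\bigotimes_{0<i<m}\sqrt{P(\zeta_i)},\qquad\Phi=\sqrt{P(z,\alpha)} .$$

Let $s_i\ge0$ be the entanglement entropy of $\sqrt{P(\zeta_i)}$ across $g_i$. The blocks have dimension at most $q^{Cn}$, so Fannes' inequality gives, for $0<i<l<m$,
$$S(g_i,g_l)=s_i+s_l+S_\Phi(\alpha_i,\dots,\alpha_{l-1})+o(1).\tag{7.1}$$
The third term is the entropy of these registers in $\Phi$. It lies between $0$ and $Cn^{3b}$.

To evaluate it, raise the threshold from $t$ and sort the descending $t$-slopes into *groups*. When an ascent disappears, the groups of the two adjacent descents unite. When a descent disappears, its group is *closed*.

Suppose that a slope of height $f$ disappears inside the window. By (R1) its neighbours have height at least $f+\gamma$. Apply (6.1) at time $e^{f+\gamma/2}$.

- If the slope is an ascent, a black rung joins the spines of its two neighbours. These spines meet all the rungs found at earlier mergings.
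- If the slope is a descent, the white spines of its neighbours and two white rungs surround it.

By induction, up to a tiny probability, each closed group is the set of spines of a single cluster enclosed in the window. Its label is uniform and independent of everything else in $(z,\alpha)$. So it contributes to $\Phi$ a factor $q^{-1/2}\sum_u|u\dots u\rangle$.

The singlets of a group join each member to the next, and the last to the first. If the group has members both inside and outside an interval, exactly two of its singlets leave that interval.

Let $N(y,y')$ be the number of singlets of height at least $t$ with exactly one end in $[y,y']$. If all the groups meeting $[g_i,g_l]$ are closed inside the window, we obtain
$$S(g_i,g_l)=s_i+s_l+\tfrac12\log q\;N(g_i,g_l)+o(1).\tag{7.2}$$

## 8. The limiting entropy

We first bound the entropy on exceptional events. Let $Y_n$ be the supremum of $S(y,y')$ over $0\le y<y'\le n$ and over all chains with the given couplings on the window.

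**Lemma 8.** *For every $\eta>0$, $\ \|Y_n\|_2=O(n^\eta)$.*

*Proof.* Divide $[0,n]$ into $M'$ blocks of even length, and let $Y^{(i)}$ be the corresponding copies of $Y_{n/M'}$. They have bounded dependence range. By subadditivity, $Y_n\le\sum_iY^{(i)}$.

On $\mathcal G_n$ we can do better. Move each end of an interval inwards to a cut $g_i$, at a cost of at most $2\max Y^{(i)}$. By (7.1), $s_i\le S(g_i,g_{i+1})+1\le2\max Y^{(i)}+1$. Using (7.1) once more, we get $Y_n\le C\max Y^{(i)}+Cn^{3b}$.

Now apply (6.3) with an arbitrary exponent $p'\ge2$. For large $n$,
$$\|Y_n\|_{p'}\le C_{p'}M'^{1/p'}\|Y_{n/M'}\|_{p'}+Cn^{3b}.$$
For $M'$ large this yields $\|Y_n\|_{p'}=O(n^{2/p'}+n^{4b})$. Both $1/p'$ and $b$ can be taken arbitrarily small. $\square$

Take $b=a$ from now on. Given a large even $L$, define $n$ by $L=n^{1-b/4}$, and let $L'$ be an even integer close to $n^{1-b/2}$. Let $\mathcal Y$ be a fixed finite set of points, each either a multiple of $L$ or $\pm L'$. To $\mathcal G_n$ we add the following conditions.

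1. All of $\mathcal Y$ lies in one slope at the threshold $\sigma n^{1/2-b/16}$. The slope covering $0$ then changes direction twice before the threshold $\sigma n^{1/2-b/32}$, within the window.
2. On every interval in the window, of length $d\ge L'/8$, the oscillation of $B$ lies between $8\sigma\sqrt d/\log n$ and $\frac18\sigma\sqrt d\log n$.
3. No $(\sigma\sqrt{L'}/\log n)$-extremum lies within $3n^{1-b}$ of $\mathcal Y$.

By appendix B these fail with probability at most $n^{-c}$. The first condition closes all the groups near $\mathcal Y$, so (7.2) applies. The other two imply that no singlet longer than $L'/4$ ends within $3n^{1-b}$ of $\mathcal Y$.

We now extend (7.2) to arbitrary cuts. Since the state is pure, we may regard the chain as a circle. For disjoint arcs $A$ and $A'$, let $\mathcal J(A,A')$ be their mutual information conditioned on an arc between them. By strong subadditivity $\mathcal J$ is non-negative and additive in each argument.

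Let $y\in\mathcal Y$ lie between $g_i$ and $g_{i+1}$. Let $A'$ be an arc bounded by two of the cuts $g_l$, at distance at least $L'/4$ from $y$. By (7.2), $\mathcal J([g_i,g_{i+1}],A')$ equals $\log q$ times the number of singlets between these arcs, up to $o(1)$. There are no such singlets. Therefore
$$0\le\mathcal J([y,g_{i+1}],A')\le\mathcal J([g_i,g_{i+1}],A')=o(1).$$
This says that $S(y,g_l)-S(g_{i+1},g_l)$ does not depend on the distant cut $g_l$, up to $o(1)$. The same is true of the corresponding difference of the numbers $N$.

Arguing in the same way at a second point, we find numbers $s(y)$ such that, for $y<y'$ in $\mathcal Y$,
$$S(y,y')=s(y)+s(y')+\tfrac12\log q\;N(y,y')+o(1).\tag{8.1}$$

*Proof of theorem 2.* In the conditional mutual information the terms $s(y)$ of (8.1) cancel. What remains is $\log q$ times the number of singlets joining $A_1$ to $A_3$. By Brownian scaling the law of this number depends neither on $L$ nor on the variance of $B$. $\square$

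*Proof of theorem 1.* Define
$$\mathcal E_L(y)=\tfrac12\big[S(y-L,y)+S(y,y+L)-S(y-L,y+L)\big].$$
By (8.1), up to $o(1)$, the difference $\mathcal E_L(0)-\mathcal E_{L'}(0)$ equals $\frac12\log q$ times a number of singlets. These are the singlets that straddle $0$ and lie in $[-L,L]$ but not in $[-L',L']$.

Compare this with the number of straddling singlets of height between $\sigma\sqrt{L'}$ and $\sigma\sqrt L$. By condition 2, the two counts differ only by singlets whose height is within a factor $\log n$ of one of these two values. By (B.1) in appendix B, such singlets have mean number $O(\log\log L)$. Again by (B.1), the second count is $\frac16\log(L/L')+o(\log L)$ in $L^1$.

The exceptional event contributes $o(1)$, by lemma 8 and the Cauchy–Schwarz inequality. Hence
$$F(L):=\mathbb E\sup\Big|\mathcal E_L(0)-\frac{\log q}{12}\log L\Big|\quad\text{satisfies}\quad F(L)\le F(L')+o(\log L).$$
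Here the supremum is over chains with the given couplings on $[-L^2/2,L^2/2]$. Since $\log L'/\log L$ tends to a constant less than one, iteration gives $F(L)=o(\log L)$.

Finally, by (8.1), $S_L-\mathcal E_L(0)-\mathcal E_L(L)$ equals $\frac12\log q$ times the number of singlets joining $[0,L]$ to the complement of $[-L,2L]$, up to $o(1)$. These singlets straddle $0$ or $L$ and have height at least $\sigma\sqrt L/\log n$.

Those of height at most $\sigma\sqrt L\log n$ have mean number $O(\log\log L)$. Each of the others has a $(\sigma\sqrt L\log n)$-extremum in $[0,L]$, so their mean number is $o(1)$. Therefore
$$S_L=\frac{\log q}{6}\log L+o(\log L)$$
in the stated sense. Changing $L$ by one changes the entropy by at most $\log q$, which covers odd $L$. $\square$

## Appendix A. The Heisenberg chain as a Potts chain

This is the equivalence of [21]. Put $u_x=-\sigma^1_x\sigma^1_{x+1}$ and $v_x=-\sigma^2_x\sigma^2_{x+1}$, where $\sigma^1,\sigma^2$ are Pauli matrices. Then
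$$\tfrac14-\mathbf S_x\cdot\mathbf S_{x+1}=\tfrac14(1+u_x)(1+v_x).$$
These involutions commute, except that $u_x$ anticommutes with $v_{x\pm1}$.

Write a four-state spin as two qubits, with Pauli matrices $X,Z$ and $X',Z'$. The same relations hold for
$$u_x=X_x,\quad v_x=X'_x\quad(x\text{ odd}),\qquad u_x=Z'_{x-1}Z'_{x+1},\quad v_x=Z_{x-1}Z_{x+1}\quad(x\text{ even}).$$
Moreover $\frac14(1+u_x)(1+v_x)=\Pi_x$.

For $2N$ Heisenberg spins, or $N$ Potts spins, the algebra has four simple blocks of dimension $4^{N-1}$. Each occurs once in both representations. So the representations are equivalent, and the unique ground states correspond.

Consider a block that begins and ends with an odd bond. In either representation its reduced density matrix commutes with the two global spin flips. It therefore belongs to the algebra generated by the bonds of the block, and the two reduced density matrices have the same spectrum.

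Other blocks differ by at most two spins, which is harmless in theorem 1. For theorem 2 we use the monotonicity of $\mathcal J$. With $q=4$ we have $\frac16\log q=\frac13\log2$ and $\log q=2\log2$.

## Appendix B. Brownian slopes

By [10], the $t$-extrema of standard Brownian motion form a stationary renewal process, and the slopes are independent. Apart from the size-biased slope covering the origin, they have the following properties.

- The height is $t$ plus an exponential variable of mean $t$.
- The length has Laplace transform $1/\cosh(t\sqrt{2\lambda})$.
- Seen from either end, the slope is a three-dimensional Bessel process until it reaches height $t$.

We bound expected numbers of bad slopes, so by stationarity the size bias does not matter. The window contains about $n^{2b}$ slopes.

A given height, or a given difference of two extreme values, falls in a prescribed interval of length $2\gamma$ with probability $O(\gamma/t)$. So (R1) fails with probability $O(n^{5b-\varepsilon})$. The failure of (R2) is negligible, as is the absence of tall ascents.

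A Bessel process falls below $\lambda\sqrt d$ during $[d,2d]$ with probability at most $C\lambda$. After reaching height $t$, a slope stays above $\gamma$ by (R1). Summing over dyadic $d$, (R3) fails with probability $O(n^{2b-\varepsilon}\log n)$ on the event (R1).

Let $K(x)$ be the number of times that the slope covering the origin changes direction as the threshold runs from $1$ to $x$. This is the number of singlets that straddle the origin and have height in that range. Cheliotis [11, theorem 1 and corollaries 1–4] proved that
$$\mathbb E\,z^{K(x)}=c_+(z)x^{\lambda_+}+c_-(z)x^{\lambda_-},\qquad\lambda_\pm=\tfrac12\big(-3\pm\sqrt{5+4z}\big),$$
with explicit analytic coefficients, for $z\notin(-\infty,-5/4]$. He also proved that $K(x)/\log x\to1/3$ almost surely. Consequently
$$\mathbb E\,K(x)^2=O(1+\log^2x),\qquad\frac{K(x)}{\log x}\to\frac13\ \text{ in }L^1,\qquad\mathbb P(K(x)\le1)=O(x^{-c}).\tag{B.1}$$

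The last bound, together with the density $t^{-2}$ of the $t$-extrema, gives conditions 1 and 3 of section 8. Condition 2 fails with negligible probability, by the Gaussian and small ball estimates for Brownian motion.
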